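\documentclass[reqno]{amsart}
\usepackage[left=1.25in,right=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\bx}{\square}
\newcommand{\nt}[1]{\|#1\|_{\mathbb T}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Modular invariants of $SU(N)$ and Fourier duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the modular invariants of $SU(N)$ at level $k$ for all but finitely many pairs $(N,k)$ with $k\neq N-2,N,N+2$: each is a simple current invariant or the conjugate of one. Rank and level vary independently, and there is no arithmetic condition on $N+k$. This confirms, up to finitely many pairs, a prediction made by Gannon in 1995. Consequently, in this range the diagonal of every modular invariant is the spectrum of a higher Dynkin diagram.
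\end{abstract}
\maketitle

\section{Introduction}

In 1987, Cappelli, Itzykson and Zuber showed that the modular invariants of $SU(2)$ follow an $ADE$ pattern \cite{CIZ}. In 1994, Gannon obtained the list for $SU(3)$ \cite{G94}. Liu and Wu \cite{LW} extended Coxeter exponents to the higher Dynkin diagrams of Di Francesco, Zuber and Ocneanu. They recorded the question of Kac and Gannon on matching these exponents with diagonals of modular invariants. The passage from a module category to a modular invariant is understood \cite{BEK,KH}. For a correspondence in the other direction, one has to know all modular invariants.

In 1995, Gannon classified the invariants of $SU(N)$ whose vacuum couples only to simple currents \cite{G95}. He expected that, apart from a small number of ranks, there are no others unless $k=N-2,N$ or $N+2$. In this paper we prove the following.

\begin{theorem}\label{main}
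There is an absolute constant $n_0$ with the following property. If $N+k\ge n_0$ and $k\notin\{N-2,N,N+2\}$, then every modular invariant of $SU(N)$ at level $k$ is a simple current invariant or its conjugate.
\end{theorem}

The three levels must be excluded, since conformal embeddings produce exceptional invariants there for every large $N$. We do not classify the invariants at those levels, and we do not compute $n_0$.

We regard a modular invariant as a random pair of subsets of $\Z_{N+k}$ in \S\ref{pre}. In \S\ref{four}, Fourier duality shows that the vacuum of an exceptional invariant couples to a weight whose Young diagrams have sides about $\sqrt N$. In \S\S\ref{par}--\ref{res} we pass to a self-dual weight which is minimal among its neighbours. In \S\ref{gram} we exclude that weight by the positivity of a few Gram matrices. The results are collected in \S\ref{sum}.

\section{Background}

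The classification was known at all levels for $N\le3$ \cite{CIZ,G94}, and in all ranks for $k\le3$ \cite{G97}. Recent progress concerns module categories. Ocneanu observed that small weights stay irreducible under induction, and Schopieray derived level bounds in rank two \cite{Sch}. Gannon combined this with Galois symmetry and bounded exceptional levels by roughly the cube of the rank \cite{G23}. Edie-Michell and Gannon classified module categories for $N\le7$ and for generic $k$ \cite{EG}. Edie-Michell and Katumba treated quantum subgroups with a generator on two strands, uniformly in $N$ and $k$ \cite{EK}. A modular invariant need not come from a module category, so these results do not classify modular invariants.

Lemma \ref{test} and Proposition \ref{small} are numerical versions of the arguments of Ocneanu and Gannon. The use of twists and multiplicity bounds for pairs of Young diagrams follows \cite{EK}. Lemma \ref{bass} uses the classical method for relations among cyclotomic units \cite{Bass}.

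\section{Preliminaries}\label{pre}

Let $n=N+k$, $\zeta=e^{2\pi i/n}$ and $s_\ell(d)=\sin(\pi\ell d/n)$. A \textbf{unit} is an integer coprime to $2n$, and $\nt{x}$ is the distance from $x$ to $\Z$. Level $k$ weights are dominant weights $\lambda$ of $GL_N$ with $\lambda_1-\lambda_N\le k$, modulo the determinant. A \textbf{modular invariant} is a matrix $M$ of non-negative integers, indexed by these weights, which commutes with the Kac--Peterson matrices $S,T$ and has $M_{00}=1$.

Let $J$ rotate the affine Dynkin diagram and let $C$ be charge conjugation. Put $k'=n$ if $N$ and $k$ are both odd, and $k'=k$ otherwise. For $d\mid N$ with $k'd$ even, the \textbf{simple current invariant} $I_d$ has entries
\[
(I_d)_{\lambda\mu}=\#\Big\{1\le j\le N/d:\ \mu=J^{dj}\lambda,\ \ \textstyle\sum_i\lambda_i+djk'/2\equiv0 \bmod N/d\Big\}.
\]

\begin{theorem}[{\cite[Theorem 2.1]{G95}}]\label{gannon}
Suppose $n>18$ and $M_{\lambda0}=M_{0\lambda}=0$ unless $\lambda=J^j0$ for some $j$. Then $M=I_d$ or $M=CI_d$ for some $d$.
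\end{theorem}

Attach to $\lambda$ the set $X_\lambda=\{\lambda_i+N-i\}\subset\Z_n$, taken up to translation. The weights $J^j0$ are exactly those giving the interval $I=\{0,\dots,N-1\}$. For an $N$-subset $X$, let $\chi_\lambda(X)$ be the character at $\mathrm{diag}(\zeta^{-x})_{x\in X}$, and put
\[
\pi(X)=n^{-N}\prod_{x\ne y\in X}|\zeta^x-\zeta^y|.
\]
Call $\lambda$ \textbf{neutral} if $\sum\lambda_i=0$. We have $S_{0\mu}^2=\frac nN\pi(X_\mu)$, and $S_{\lambda\mu}/S_{0\mu}=\chi_\lambda(X_\mu)$ for neutral $\lambda$. For $\ell$ coprime to $n$, Weyl's formula gives
\begin{equation}\label{weyl}
\chi_\lambda(\ell I)=\prod_{i<j}\frac{s_\ell(\lambda_i-\lambda_j+j-i)}{s_\ell(j-i)},\qquad
|\chi_\lambda(\ell I)|^2=\frac{\pi(\ell X_\lambda)}{\pi(\ell I)}.
\end{equation}
The first identity holds up to a phase, which is $1$ for neutral $\lambda$.

\begin{proposition}
Let $(X,Y)=(X_\mu,X_\nu)$ with probability $S_{0\mu}M_{\mu\nu}S_{0\nu}$. For neutral level $k$ weights $\lambda,\kappa$ and $\ell$ coprime to $n$:
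\begin{itemize}
\item[(M1)] $\E\,\chi_\lambda(X)\overline{\chi_\kappa(Y)}=M_{\lambda\kappa}$ is a non-negative integer;
\item[(M2)] if $M_{\lambda0}$ or $M_{0\lambda}$ is non-zero, then $\frac12(\lambda,\lambda+2\rho)\in n\Z$ and $\chi_\lambda(\ell I)>0$;
\item[(M3)] $X=Y=\ell I$ with probability at least $\pi(\ell I)$;
\item[(M4)] $\E\sqrt{\pi(\ell X)\pi(\ell Y)/\pi(X)\pi(Y)}=1$.
\end{itemize}
\end{proposition}

\begin{proof}
(M1) is $SMS^*=M$, and the congruence in (M2) is $TM=MT$. By \cite{CG}, a Galois automorphism $\sigma$ with $\sigma\zeta=\zeta^\ell$ gives a permutation of the weights and signs $\epsilon$ such that
\[
X_{\sigma\lambda}=\ell X_\lambda,\qquad \sigma(S_{\lambda\mu})=\epsilon(\lambda)S_{\sigma\lambda,\mu},\qquad M_{\lambda\mu}=\epsilon(\lambda)\epsilon(\mu)M_{\sigma\lambda,\sigma\mu}.
\]
As $M\ge0$, we get $M_{\sigma\lambda,\sigma\mu}=M_{\lambda\mu}$, and the signs agree when $M_{\lambda\mu}\neq0$. The remaining assertions follow.
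\end{proof}

Call $(X,Y)$ \textbf{exceptional} if with positive probability exactly one of $X,Y$ is an interval. By Theorem \ref{gannon}, it suffices to exclude exceptional pairs satisfying (M1)--(M4).

Write $[a,b]$ for the character with highest weight $(a_1,a_2,\dots,-b_2,-b_1)$, where $a,b$ are partitions. Level-rank duality \cite{KN} states that $\pi(X)=\pi(X^c)$, and that $[\alpha,\beta](X)=[\alpha^T,\beta^T](X^c)$ for neutral level $k$ weights. The \textbf{content} of the box $(i,j)$ is $j-i$, and $c(\alpha)$ is the sum of the contents of $\alpha$. If $|\alpha|=|\beta|=m$, the congruence in (M2) reads
\begin{equation}\label{twist}
mN+c(\alpha)+c(\beta)\equiv0\pmod n.
\end{equation}
So (M1)--(M4) and exceptionality survive the passage to complements.

\emph{From now on we assume, for a contradiction, that there is a sequence of exceptional pairs with $n\to\infty$, $2\le N\le k$ and $k-N\notin\{0,2\}$.} Asymptotic notation refers to this sequence, and we pass to subsequences freely.

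A partition is \textbf{short} if it has at most $N/10$ rows and columns. For short $\alpha,\beta$ of equal size, put $v(\alpha,\beta)=\E[\alpha,\beta](X)=v(\beta,\alpha)$. We identify partitions with Schur functions and extend $v$ and $[\,,]$ bilinearly. Let $\ip fg=\E f(X)\overline{g(X)}$ for $f,g$ homogeneous of the same degree. Koike's product formula \cite{Ko} gives, for short partitions,
\begin{equation}\label{koike}
\ip{[a,b]}{[a',b']}=\sum_{\kappa,\tau}v\big((a/\kappa)(b'/\tau),\,(a'/\kappa)(b/\tau)\big).
\end{equation}
All terms are non-negative. If two vectors of norm one have inner product at least one, they agree almost surely, hence at every $\ell I$ by (M3).

\begin{definition}
A \textbf{vacuum pair} is a pair of non-empty short partitions with $v(\alpha,\beta)>0$. It is a \textbf{loop} if $\alpha=\beta$, and then we also call $\alpha$ a loop. It is a \textbf{twin} if $\alpha\ne\beta$ and $\|\chi_\alpha\|=\|\chi_\beta\|=1$. For a twin, $\chi_\alpha=\chi_\beta$ almost surely.
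\end{definition}

\begin{lemma}\label{descent}
A vacuum pair is a loop or a twin, or else one of its members contains both members of a smaller loop or twin.
\end{lemma}

\begin{proof}
Use induction on the size. If $\|\chi_\alpha\|>1$, then by \eqref{koike} either $\alpha$ is a loop, or it contains both members of a smaller vacuum pair. In the statement we regard a loop which is itself a member of the pair as smaller than the pair.
\end{proof}

\begin{lemma}\label{local}
Suppose two vacuum pairs differ by $O(1)$ boxes with contents $o(N)$, and their sizes differ by at most one. Then they have the same size and the same value of $c(\alpha)+c(\beta)$.
\end{lemma}

\begin{proof}
Subtract the congruences \eqref{twist} and use $N\le n/2$.
\end{proof}

\section{Fourier duality}\label{four}

\begin{lemma}\label{test}
Let $f=|\chi_\alpha|^2$ with $4\alpha_1\le k$. If $\E f(X)f(Y)>1$, then $M_{\lambda0}+M_{0\lambda}>0$ for some constituent $\lambda\ne0$ of $f^2$.
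\end{lemma}

\begin{proof}
Suppose not. By (M1), $M_{\lambda\kappa}\ge1$ for some non-zero constituents $\lambda,\kappa$ of $f$, and $\E|\chi_\lambda(X)|^2=\E|\chi_\kappa(Y)|^2=1$. Thus $\chi_\lambda(X)=\chi_\kappa(Y)$ almost surely, and in particular $\chi_\lambda(I)=\chi_\kappa(I)$.

If $Y=I$, then $\chi_\lambda(X)=\chi_\lambda(I)$. Every level $k$ weight satisfies $|\chi_\mu(X)|\le|\chi_\mu(I)|$ by Perron--Frobenius, and $|\chi_\lambda|^2$ contains the adjoint character. So $|\sum_{x\in X}\zeta^x|$ is maximal, and $X$ is an interval. The converse is symmetric, contrary to exceptionality.
\end{proof}

\begin{proposition}\label{small}
We have $N>n^{1/4}$ for large $n$.
\end{proposition}

\begin{proof}
Suppose $N\le n^{1/4}$. Let $p=O(\log n)$ be the least prime not dividing $n$, and let $\alpha=(p-1)(N-1,\dots,1,0)$. Then $f(X)=\pi(pX)/\pi(X)$ and $f(I)>1$. By (M4), (M3) and the Cauchy--Schwarz inequality, $\E f(X)f(Y)>1$. But each constituent $\lambda\ne0$ of $f^2$ has $0<(\lambda,\lambda+2\rho)=O(p^2N^3)=o(n)$. This contradicts Lemma \ref{test} and (M2).
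\end{proof}

\begin{theorem}\label{short}
After possibly exchanging $X$ and $Y$, there is a vacuum pair whose members have at most $N^{1/2+o(1)}$ rows and columns.
\end{theorem}

\begin{proof}
Fix $0<\epsilon<1/10$, and put $L=N^{1/2+\epsilon}$ and $U=n/L$. We find a unit $\ell$ and a partition $\alpha$ with at most $L$ rows and columns such that $\pi(\ell X_\alpha)^2>\pi(\ell I)$. By \eqref{weyl} and (M3), Lemma \ref{test} then applies. Letting $\epsilon\to0$ slowly gives the theorem.

For $Z\subset\Z_n$ of size $N$, let $\widehat Z(j)=\sum_{z\in Z}\zeta^{jz}$. Expanding logarithms gives
\begin{equation}\label{cost}
-\log\pi(Z)=N\log n+\sum_{j\ge1}\frac{|\widehat Z(j)|^2-N}{j}=\sum_{j=1}^n\frac{|\widehat Z(j)|^2}{j}+O(N\log n).
\end{equation}
The tail is bounded by partial summation, since $|\widehat Z|^2$ sums to $nN$ over a period.

\emph{Choice of $\ell$.} At least $Un^{-o(1)}$ units $\ell\in[U,2U]$ satisfy $\nt{\ell N/n}\ge1/50$. Indeed, if $|N/n-1/2|\le1/(10U)$, all of them do. Otherwise $\nt{2N/n}\ge1/(5U)$, so $\nt{jN/n}\ge1/25$ for some even $j\le U/2$. Then one of $\ell,\ell+j$ satisfies the inequality. By inclusion--exclusion, both are units for $Un^{-o(1)}$ values $\ell\in[U,3U/2]$.

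Put $\Gamma(\ell)=\sum_{L/4<j\le n}j^{-1}\min(N^2,\nt{j\ell/n}^{-2})$. Grouping terms by $z=j\ell$ and using the divisor bound, we get
\[
\sum_{U\le\ell\le2U}\Gamma(\ell)\le Un^{o(1)}\sum_{n/4\le z\le2nU}\frac{\min(N^2,\nt{z/n}^{-2})}{z}\le UNn^{o(1)}.
\]
So one of the units above has $\Gamma(\ell)\le Nn^{o(1)}=o(L^2)$. Put $t=\ell/n\in[1/L,2/L]$. The term $j=1$ of \eqref{cost} gives $-\log\pi(\ell I)\gg L^2$.

\emph{Choice of $\alpha$.} The progression $\ell I$ winds $Nt$ times round the circle, and we spread its last incomplete turn evenly. Let $N_0=\lceil\lfloor Nt\rfloor/t\rceil$ and $r=N-N_0$, so that $L\ll r<1/t$. Define $\alpha$ by
\[
X_\alpha=\{0,\dots,N_0-1\}\cup\{N_0+\lfloor i/(rt)\rfloor:0\le i<r\}.
\]
It has at most $L$ rows and columns. Split $\widehat{\ell X_\alpha}(j)=A_j+B_j$ accordingly.

Since $\nt{N_0t}\le t$, we have $A_j=O(1)$ for $j\le L/4$. For all $j$ we have $|A_j|\le\min(N,\nt{jt}^{-1})$. Thus $\sum_{j\le n}|A_j|^2/j=o(L^2)$.

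Comparison with the $r$-th roots of unity gives $|B_j|\le2\pi j$ for $j\le L^{1/3}$. For $L/4$ consecutive values of $j$, the points $jt$ are $1/L$-separated modulo $1$. So $\sum|B_j|^2=O(L^2)$ over such a block, by the large sieve inequality \cite{MV}. Thus $\sum_{j\le n}|B_j|^2/j=O(L^{5/3}+L\log n)$.

By \eqref{cost}, $-\log\pi(\ell X_\alpha)=o(L^2)$, as required.
\end{proof}

\section{Galois parity}\label{par}

\begin{definition}
The sequence is \textbf{major} if there are a fixed $\gamma\in(0,1)$ and coprime integers $a_0,q$ with $1\le q=n^{o(1)}$ and $|qN-a_0n|\le n^{1-\gamma}$. It is \textbf{minor} if no subsequence is major. It is \textbf{resonant} if it is major with $q\ge2$, and \textbf{generic} if it is minor or major with $q=1$.
\end{definition}

We may assume that the sequence is resonant or generic. Let $m_0\le N^{1+o(1)}$ be the size of the pair in Theorem \ref{short}. Let $\omega$ be the number of primes dividing $2n$, and put $H=2^\omega\log^3n$. The following quantities are at most $n^{o(1)}$:
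\[
H,\qquad m_0/N,\qquad q\ \text{(major case)},\qquad \max_{1\le j\le8H}\nt{jN/n}^{-1}\ \text{(minor case)}.
\]
Choose $K=n^{o(1)}$ so large that they are at most $K^{o(1)}$. Put $R=N/\sqrt K$ and $R_0=N^{9/10}$. In the generic case, this choice gives:
\begin{itemize}
\item[(G)] If $|i|\le4$, $|y|\le4R$ and $iN+y$ has order at most $2H$ in $\Z_n$, then $i=y=0$.
\end{itemize}

\begin{lemma}\label{parity}
Let $D\subset[N-R,N+R]$ be a non-empty set of integers of even size, with $\prod_{d\in D}s_\ell(d)>0$ for all units $\ell$. Suppose that either $|D|=O(1)$, or the sequence is generic, $|D|=O(K)$, and all but $O(1)$ elements are within $3R_0$ of $N$. Then the sequence is major with $q=2$, and $D=n-D$.
\end{lemma}

\begin{proof}
If $q=2$, first delete all two-element subsets $\{d,n-d\}$, which contribute squares. Assuming that $D$ is still non-empty, we find a sign change.

We shall choose an even $u$, integers $c_d\equiv ud\bmod 2n$ with $\sum|c_d|\le nK^{-\epsilon}$ for a fixed $\epsilon>0$, and $d_0\in D$ with $|c_{d_0}|$ maximal and non-zero. Given these, define characters
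\[
\theta_d(\ell,s)=(\ell d+sc_d)/n\in\mathbb R/\Z\qquad\text{on }\ \Z_{2n}\times\mathbb R/n\Z.
\]
The finite group $Z=\ker\theta_{d_0}$ maps onto $\Z_{2n}$. Take $(\ell,s)\in Z$ uniformly. It suffices to show that
\begin{equation}\label{event}
\mathbb P\big(\ell\text{ is a unit, and }\theta_d\ne0\text{ for all }d\ne d_0\big)\ge1/\log n.
\end{equation}
Indeed, $\theta_d$ is uniform on a finite subgroup, so $0<\nt{\theta_d}\le H|c_d|/n$ has probability at most $2H|c_d|/n$. Hence some point of the event \eqref{event} has $\nt{\theta_d}>H|c_d|/n$ for all $d\ne d_0$. By inclusion--exclusion, there are integers $j_-<s<j_+$ within $H$ of $s$ such that $\ell+j_\pm u$ are units. Between these units only the factor $d_0$ changes sign, a contradiction.

\emph{Major case.} Take $u=2q$ and $c_d=2(qd-a_0n)$. Put $\psi(\ell,s)=(\ell+su)/n$, so that $\theta_d=(d-d_0)\psi$ on $Z$. Let $e=|\psi(Z)|$. Then $e\psi=b\theta_{d_0}$ for an integer $b$, that is, $e\equiv bd_0\bmod n$ and $eu=bc_{d_0}$. These force $q\mid b$, so $e\ge|qd_0-a_0n|$. Also $e\le|c_{d_0}|$, since $c_{d_0}\psi=u\theta_{d_0}$.

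With probability at least $\prod_{p\mid2ne}(1-1/p)^2\ge1/\log n$, the number $\ell$ is a unit and $\psi(\ell,s)$ generates $\psi(Z)$. At such a point, $\theta_d=0$ with $d\neq d_0$ implies
\[
e\le|d-d_0|\le2|qd_0-a_0n|/q\le2e/q.
\]
This is impossible for $q\ge3$. For $q=2$ it gives $d=n-d_0$, which was deleted. For $q=1$ we have $a_0=0$, and $|d-d_0|\ge d_0$ is false. This proves \eqref{event}.

\emph{Minor case.} Call $d$ central if $|d-N|\le3R_0$. If $D$ has two central elements, apply Dirichlet's simultaneous approximation theorem to $N/n$ and the non-central $d/n$, with denominator $u/2\le n^{1/20}$. Otherwise $|D|=O(1)$, and we apply it to all $d/n$ with $u/2\le K^{1/4}$. The least residues $c_d$ are as small as required. They are not all zero, since $0<|u(d-d')|<n$ for some $d,d'\in D$.

For $d\ne d_0$, let $b_d=|\theta_d(Z)|$. Then $b_d\theta_d=a_d\theta_{d_0}$ for an integer $a_d$ with $|a_d|\le b_d$, so $b_dd\equiv a_dd_0\bmod n$. If $b_d\le H$, then $\nt{(b_d-a_d)N/n}\le2HR/n$. This forces $a_d=b_d$ and then $d=d_0$. So $b_d>H$.

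Suppose two central elements $d,d'$ had $b_d,b_{d'}\le K^2$. Then $a_d\ne0$ by minority, and $a_{d'}b_dd\equiv a_db_{d'}d'\bmod n$. Equal coefficients would give $d=d'$. Unequal ones give $\nt{jN/n}\le6K^4R_0/n$ for some $1\le j\le2K^4$, contrary to minority. Therefore
\[
\sum_{d\ne d_0}\mathbb P(\theta_d=0)=\sum_{d\ne d_0}1/b_d=O(1/H+1/K),
\]
and \eqref{event} follows.
\end{proof}

For partitions $\alpha\ne\alpha'$, let $D(\alpha,\alpha')$ consist of the integers occurring an odd number of times among $N+2c\pm1$, where $c$ runs over the contents of the boxes in the symmetric difference. Let $c_-$ and $c_+$ be the extreme such contents. Each occurs once, so $N+2c_--1$ and $N+2c_++1$ are the extremes of $D(\alpha,\alpha')$.

\begin{corollary}\label{mirror}
Suppose each of $\alpha\neq\alpha'$ is a loop or empty, and $D=D(\alpha,\alpha')$ satisfies the range and size conditions of Lemma \ref{parity}. Then $q=2$, $D=n-D$, and $c_-+c_+=(k-N)/2$.
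\end{corollary}

\begin{proof}
In \eqref{weyl} for $[\alpha,\alpha]$, the factors $(i,j)$ and $(N+1-j,N+1-i)$ agree. So $[\alpha,\alpha](\ell I)$ has the sign of $\prod_{\bx\in\alpha}s_\ell(N+2c+1)s_\ell(N+2c-1)$. Apply (M2) and Lemma \ref{parity}.
\end{proof}

A partition is \textbf{near} $\alpha$ if it has $O(1)$ boxes outside $\alpha$; it may be much smaller. A pair is near $\alpha$ if both members are. Statements about nearness hold for each fixed bound when $n$ is large. Let $\Psi(\alpha)$ be the sum of the squared contents.

\begin{definition}
A loop $\alpha$ with at most $R/10$ rows and columns is \textbf{isolated} if
\begin{itemize}
\item[(1)] no loop or twin near $\alpha$ has size less than $|\alpha|$;
\item[(2)] no twin near $\alpha$ has size $|\alpha|$;
\item[(3)] every loop $\alpha'$ near $\alpha$ of size $|\alpha|$ has $\Psi(\alpha')\le\Psi(\alpha)$.
\end{itemize}
\end{definition}

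\section{The generic case}

\begin{lemma}\label{bass}
In the generic case, no twin has both members with at most $R/2$ rows and columns.
\end{lemma}

\begin{proof}
Apply the hook-content formula to $|\chi_\alpha(\ell I)|=|\chi_\beta(\ell I)|$. We obtain an even function $g$ on $\Z_n\setminus\{0\}$, supported in $A=\{iN+y:|i|\le1,|y|\le R\}$, with
\begin{equation}\label{rel}
\sum_dg(d)\log|1-\zeta^{\ell d}|=0\qquad\text{for all }\ell\in\Z_n^\times.
\end{equation}
By (G), $g\ne0$, because the contents determine a partition.

Eliminate each $d$ of order $2\bmod4$ using $|1-\zeta^{\ell d}|=|1-\zeta^{2\ell d}|/|1-\zeta^{\ell(d+n/2)}|$. The new points have odd order. By (G), $A+n/2$ is disjoint from $A\cup2A$, so $g$ remains non-zero.

Take $d$ in the support, of maximal order $f$. Pair \eqref{rel} with an even primitive Dirichlet character $\xi$ modulo $f$. Only points of order $f$ contribute, and $L(1,\xi)\ne0$. So the restriction of $g$ to those points is orthogonal to $\xi$. Being even, it is a combination of imprimitive characters.

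For each prime $p\mid f$, choose $x_p\in\Z_n$ of order $p$ such that $d+x_p$ has order $f$. There are at least $\max(1,p-2)$ choices. For a set $F$ of such primes, put $x_F=\sum_{p\in F}x_p$. Each imprimitive character is unchanged by one of these shifts, so
\[
\sum_F(-1)^{|F|}g(d+x_F)=0.
\]
Choose the $x_p$ at random, and let $F\ne\emptyset$ have product $P$. If $P\le H$, then $g(d+x_F)=0$ by (G): for even $f$ the two points would lie in $A$, and for odd $f$ we have $x_F\ne n/2$. If $P>H$, note that the support lies in nine arcs of length $4R$. So $g(d+x_F)\ne0$ with probability $O((1/H+R/n)\log n)$. The sum of these probabilities over $F$ is $o(1)$. Some choice therefore gives $g(d)=0$, a contradiction.
\end{proof}

\begin{proposition}\label{generic}
In the generic case there is an isolated loop.
\end{proposition}

\begin{proof}
Give a box weight $1$ if its content has absolute value at most $R_0$, and weight $K$ otherwise. By Theorem \ref{short} and Lemmas \ref{descent} and \ref{bass}, some loop has weight at most $m_0$. A loop $\alpha$ of least weight has at most $R_0+1+m_0/K\le R/10$ rows and columns.

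A loop near $\alpha$ has at least the same weight. So it omits $O(K)$ boxes of $\alpha$, and only $O(1)$ of weight $K$. By Corollary \ref{mirror} it equals $\alpha$. There are no twins near $\alpha$, by Lemma \ref{bass}.
\end{proof}

\section{The resonant case}\label{res}

In this section the sequence is resonant, so $N=n^{1-o(1)}$. Put
\[
\theta=N-\frac{a_0n}q,\qquad \eta=\frac{\gamma}{100},\qquad W_0=n^{1-2\eta},\qquad W=n^{1-\eta},\qquad R_1=n^{1-\eta/3}.
\]
Then $|\theta|\ll W_0\ll W\ll R_1\ll\min(R,n/q)$, each by a power of $n$.

\subsection{Identities between dimensions}
Let $\nabla f(z)=f(z+1)-2f(z)+f(z-1)$. For even $i\geq2$, put
\[
\kappa_i=\sum_{z\in\Z}(z+a_0/q)^{-i}\Big/\sum_{z\ne0}z^{-i}.
\]
By convexity, $\kappa_i\ge2^i-1$. Writing $h$ for hook lengths, define $F_1(a,b)=\cot(\pi a_0/q)(c(a)+c(b))$ and, for even $i$,
\[
F_i(a,b)=\kappa_i\Big(\sum_{a\sqcup b}(\theta+c)^i+\sum_{a\times b}\nabla(\theta+c+c')^i\Big)-\sum_{a\sqcup b}h^i.
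\]

\begin{lemma}\label{laws}
Suppose $[a,b]=[a',b']$ almost surely, $|a|=|a'|$, $|b|=|b'|$, and all contents are $O(R_1)$. Then $F_i(a,b)-F_i(a',b')=O(n^{-2})$ for $i=1,2,6$.
\end{lemma}

\begin{proof}
Formula \eqref{weyl} telescopes to
\[
\big|[a,b](\ell I)\big|=\Big|\prod_{a\sqcup b}\frac{s_\ell(N+c)}{s_\ell(h)}\prod_{a\times b}\frac{s_\ell(N+c+c'+1)\,s_\ell(N+c+c'-1)}{s_\ell(N+c+c')^2}\Big|.
\]
For $\ell\equiv1\bmod q$ and $t=\pi\ell/n$, we have $|s_\ell(N+c)|=|\sin(\pi a_0/q+(\theta+c)t)|$. The logarithm of the ratio of the two products is thus an analytic function of $t$, bounded by $n^{O(1)}$ on a disc of radius $\varrho\asymp1/(qR_1)$.

For any fixed $j$, there are $j$ positive units $\ell\equiv1\bmod q$ of size $n^{o(1)}$. They give $j$ zeros in $|t|\le\varrho n^{-\eta/4}$. By the Schwarz lemma, the function is $O(n^{O(1)-j\eta/4})$ on $|t|=1/n$. So each Taylor coefficient is smaller than any fixed power of $1/n$. Up to a constant factor, the $i$-th coefficient is $F_i(a,b)-F_i(a',b')$.
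\end{proof}

With $C(z)=\sum_az^c$, one has $\sum_a(z^h+z^{-h})=C(z)+C(z^{-1})+(z-2+z^{-1})C(z)C(z^{-1})$. Hence, for even $i$,
\begin{equation}\label{hooks}
\sum_ah^i=\sum_ac^i+\tfrac12\sum_{a\times a}\nabla(c-c')^i.
\end{equation}
In particular, up to a function of $|a|$ and $|b|$,
\begin{equation}\label{F2}
F_2(a,b)=\sum_{a\sqcup b}\big((\kappa_2-1)c^2+2\kappa_2\theta c\big).
\end{equation}

\subsection{A potential}
For a box of content $c$, put $y=\theta+2c$. Let $\Lambda=\frac nq\Z$, and define
\[
\Sigma(\alpha)=\sum_\alpha y,\qquad \Phi(\alpha)=\sum_\alpha\big(W+\max(|y|,W_0)\big),\qquad P=\Phi+\Sigma,\qquad Q=\Phi-\Sigma,
\]
\[
\Theta=\Phi+\mathrm{dist}(\Sigma,\Lambda)=\min_{\sigma\in\Lambda}\max(P-\sigma,\,Q+\sigma).
\]
Each box contributes at least $W$ to $P$ and to $Q$. By \eqref{twist}, the mean $\overline\Sigma$ of $\Sigma$ over the members of a vacuum pair lies in $\Lambda$.

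\begin{lemma}\label{pot}
Let $\sigma\in\Lambda$. If both members of a vacuum pair satisfy $Q+\sigma\le A$ and $P-\sigma\le A+n/q$, then one of them has $\Theta\le A$. The same holds with $Q+\sigma$ and $P-\sigma$ exchanged.
\end{lemma}

\begin{proof}
If $\overline\Sigma\le\sigma$, the member with smaller $\Sigma$ has $\Theta\le Q+\overline\Sigma\le A$. Otherwise $\overline\Sigma\ge\sigma+n/q$, and the other member has $\Theta\le P-\overline\Sigma\le A$.
\end{proof}

Let $\Theta_0$ be the least value of $\Theta$ on members of loops and twins. By Theorem \ref{short}, $\Theta_0\le Wn^{1+o(1)}$. Any partition with $\Theta\le Wn^{1+o(1)}$ has size at most $n^{1+o(1)}$ and contents $o(R_1)$.

Near a partition at which $P-\sigma$ and $Q+\sigma$ are at most $\Theta_0+O(R_1)$, the second hypothesis of Lemma \ref{pot} is automatic for $A\ge\Theta_0-1$. For loops and twins there, we obtain:
\begin{itemize}
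\item[(P)] If both members have $Q+\sigma\le A$, or both have $P-\sigma\le A$, then $A\ge\Theta_0$ and one member has $\Theta\le A$.
\end{itemize}

\begin{definition}
Let $(\delta_1,\delta_2)$ be a loop or twin with contents $O(R_1)$, whose members differ by $O(1)$ boxes. Order it so that $\Sigma(\delta_1)\le\sigma\le\Sigma(\delta_2)$, where $\sigma=\overline\Sigma$. Its \textbf{cost} is $\max(P(\delta_1)-\sigma,\,Q(\delta_2)+\sigma)$. It is \textbf{low} if the cost is at most $\Theta_0+1.5W$. It is \textbf{wide} if $\delta_1$ has a row, and $\delta_2$ a column, of length at least $W_0/10$.
\end{definition}

The cost of a loop is $\Theta=\Phi$.

\begin{lemma}\label{step}
If $(\alpha,\beta)$ is a twin and $r$ is a box addable to $\beta$, then for some addable box $r'$ there is a vacuum pair with members contained in $\beta+r'$ and $\beta+r$. Moreover, there is a low pair of cost at most $\Theta_0+1.1W$.
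\end{lemma}

\begin{proof}
We have $\ip{\chi_\beta}{[\beta+r,\bx]}=\ip{\chi_\alpha}{[\beta+r,\bx]}\ge v(\alpha,\beta)>0$. Expanding the left side by \eqref{koike} gives the first claim.

Let $\beta$ attain $\Theta_0$. If it is a loop, we are done. Otherwise let $\sigma\in\Lambda$ be nearest to $\Sigma(\beta)$. Choose $r$ in the row or column bordering the Durfee square, so that $|y(r)|\le W_0$. By Lemma \ref{descent} there is a loop or twin, of size $m\le|\beta|+1$, each of whose members lies in $\beta+r$ or $\beta+r'$.

If $y(r')\ge0$, both members have $Q+\sigma\le\Theta_0+2W_0+(m-|\beta|)W$. If $y(r')<0$, the same bound holds for $P-\sigma$. By (P), $m\ge|\beta|$. So the members differ from $\beta$ by at most two boxes, and $\overline\Sigma=\sigma$. Finally, $P-\sigma\le Q+\sigma$ at $\delta_1$, and the reverse holds at $\delta_2$. This bounds the cost.
\end{proof}

\subsection{Wide pairs}
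We write $h_j,e_j,p_j$ for the complete, elementary and power sum symmetric functions.

\begin{lemma}\label{wide}
Let $(\delta_1,\delta_2)$ be low and wide, of cost $A$. Then it is a twin, and there is a loop with $\Theta\le A+W_0$.
\end{lemma}

\begin{proof}
Suppose the conclusion fails. Let $m=|\delta_1|\le n^{1+o(1)}$ and $G=n^{3\eta}$. Some row among the first $G$ rows of $\delta_1$ exceeds the next by at least $4$, since otherwise $m\gg GW_0$. Its last box has content $x\gg W_0$, within $O(G)$ of the largest content. Similarly, $\delta_2$ has such a column, ending in content $-x'$.

For $j=2,3,4$, remove $j$ boxes from this row to get $a_j$, and from this column to get $a_j'$. Then
\[
\ip{[a_j,e_j]}{[a_j',h_j]}\ge v(\delta_1,\delta_2)\ge1.
\]
We claim that both vectors have norm one. By symmetry, consider the first. If its norm is larger, \eqref{koike} and Lemma \ref{descent} give a loop or twin of size $m'\le m$, whose members have at most $j$ boxes outside $a_j$. The contribution of a box to $P$ is non-decreasing and Lipschitz in its content. So both members have
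\[
P-\sigma\le A+O(G)-(m-m')W.
\]
By (P) and Lemma \ref{local}, $m'=m$. Both members therefore occur in $a_je_j$. Their total content is $c(\delta_1)+c(\delta_2)\ge2c(\delta_1)$, so all added boxes have content $x+O(G)$.

If the new pair is a loop, it has $\Theta\le A+O(G)$. By our supposition, $\delta_1=\delta_2$ is then a loop. It does not occur in $a_je_j$, so the two loops differ, and only in contents $x+O(G)$. This contradicts Corollary \ref{mirror}.

If the new pair is a twin, let the added contents be $x+z_i$ and $x+z_i'$. These multisets differ, so there is a least $p\le4$ with $\sum z_i^p\ne\sum z_i'^p$. By \eqref{hooks}, the two values of $F_6$ differ by $\sum_i\big(f(x+z_i)-f(x+z_i')\big)+O(G^4)$, where
\[
f(z)=\kappa_6(\theta+z)^6-z^6-\sum_{a_j}\nabla(z-c)^6.
\]
Here $f^{(i)}(x)\asymp\kappa_6x^{6-i}$ for $i\le6$, and $G^6=o(x)$. So the $p$-th Taylor term dominates, and the difference has absolute value $\gg x^2$. This contradicts Lemma \ref{laws} and proves the claim.

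Hence $[a_j,e_j]=[a_j',h_j]$ almost surely for $j=2,3,4$. Subtracting consecutive identities for \eqref{F2} gives, for $j=2,3$,
\[
(\kappa_2-1)(2xj-x^2)-2\kappa_2\theta x=(\kappa_2-1)(2x'j-x'^2)+2\kappa_2\theta x'+O(n^{-2}).
\]
So $x=x'$, and $\theta=0$ since $q\theta\in\Z$. Doing the same with $F_1$ gives $(x+x')\cot(\pi a_0/q)=O(n^{-2})$, so $q=2$. Thus $k=N$, which is excluded.
\end{proof}

\subsection{The remaining pairs}

\begin{lemma}\label{narrow}
Let $(\delta_1,\delta_2)$ be low, of size $m$, and not wide. Then near it there is no loop or twin of size less than $m$, and no twin of size $m$.
\end{lemma}

\begin{proof}
By symmetry, assume that $\delta_2$ has fewer than $W_0/10$ rows. Each box of a nearby partition then contributes between $W$ and $W+2W_0$ to $Q$. So a nearby partition of size $m'$ has
\begin{equation}\label{Qb}
Q+\sigma\le\Theta_0+1.6W-(m-m')W.
\end{equation}
The first assertion follows from (P) and Lemma \ref{local}. By Lemma \ref{descent}, there is no nearby vacuum pair of size less than $m$.

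Suppose $(\alpha,\beta)$ is a nearby twin of size $m$, with $\Sigma(\beta)\le\sigma$. By \eqref{Qb}, $\Phi(\beta)\le\Theta_0+1.6W$. Let $B$ be the square of side $b=\lfloor W_0/4\rfloor$. Its boxes have $|y|\le W_0$. So any $\nu\subset\beta\cup B$ of size at most $m-2$ has $\Phi(\nu)<\Theta_0$. By Lemma \ref{pot}, applied with the point of $\Lambda$ nearest to $\Sigma(\nu)$, such a $\nu$ contains no loop or twin.

For $\nu\subset\beta\cup B$ of size $m$, put $w(\nu)=v\big(((\alpha-\beta)/\bx)\,\bx,\ \nu\big)$. For $\mu\subset\beta\cup B$ of size $m+1$,
\[
0=\ip{\chi_\alpha-\chi_\beta}{[\mu,\bx]}=\sum_\kappa v\big(((\alpha-\beta)/\kappa)\,\bx,\ \mu/\kappa\big).
\]
A vacuum pair occurring with $|\kappa|\ge3$ would be a twin, by Lemma \ref{descent} and what we have just shown. Lemma \ref{step}, applied at its first member, would give a nearby vacuum pair of size less than $m$. So these terms vanish. If $w(\nu)\ne0$ for some $\nu\subset\mu$, the terms $|\kappa|=0,2$ vanish by Lemma \ref{local}. In all cases,
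\begin{equation}\label{up}
\sum_{\nu\subset\mu,\ |\nu|=m}w(\nu)=0.
\end{equation}

We deduce $w=0$. Otherwise choose $\nu$ in its support with $\nu\setminus B$ minimal, occupying $s\le m/b$ rows. The partitions with this same part outside $B$ correspond to partitions in a $(b-s)\times b$ rectangle. Equation \eqref{up} says that the operator adding one box kills the restriction of $w$ to them. That operator is injective below the middle degree, by the hard Lefschetz theorem for the Grassmannian \cite{St}. This is a contradiction.

Now let $\nu\ne\alpha$ be nearby, of size $m$, with $v(\nu,\beta)>0$. Then $v(\nu,\alpha)>0$, because $\chi_\alpha=\chi_\beta$. Lemma \ref{local} gives $c(\nu)=c(\alpha)=c(\beta)$, so $\nu$ does not arise from $\alpha$ or $\beta$ by moving one box. Thus only $\alpha$ contributes to $w(\beta)$.

The equation $w(\beta)=0$ now says that $\alpha$ has one corner and that $\beta$ arises by moving that box. Let $c,c'$ be its old and new contents. By \eqref{F2} and Lemma \ref{laws}, $c+c'=O(|\theta|)+o(1)$. Hence $\alpha\subset\beta\cup B$, and $w(\alpha)=0$ shows that $\beta$ too has one corner. Two rectangles related in this way are $(2)$ and $(1,1)$. Evaluation at $I$ gives $s_1(N+1)=s_1(N-1)$, so $k=N$, which is excluded.
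\end{proof}

\begin{proposition}\label{resonant}
In the resonant case there is an isolated loop.
\end{proposition}

\begin{proof}
By Lemmas \ref{step}, \ref{wide} and \ref{narrow}, some loop has $\Theta\le\Theta_0+1.2W$. Among the loops with least $\Theta$, choose $\alpha$ with largest $\Psi$. It is low, and it is not wide by Lemma \ref{wide}. So (1) and (2) hold by Lemma \ref{narrow}.

Let $\alpha'\ne\alpha$ be a nearby loop of the same size. By Corollary \ref{mirror}, the extreme values of $y$ on the symmetric difference are opposite. As $\alpha$ is not wide, all these boxes have $|y|\le W_0$. So $\Theta(\alpha')=\Theta(\alpha)$, and (3) holds.
\end{proof}

\section{Gram matrices at an isolated loop}\label{gram}

Let $\alpha$ be an isolated loop of size $m$. Lemmas \ref{descent} and \ref{local} give:
\begin{itemize}
\item[$(*)$] A vacuum pair near $\alpha$ of size at most $m+1$ has size $m$. Both members have content $c(\alpha)$, and one of them is a loop.
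\end{itemize}
Take $a,a'$ near $\alpha$ and $b,b'$ of equal bounded size. Apart from the trivial term, which is the product of the Hall inner products of $a,a'$ and of $b,b'$, formula \eqref{koike} reduces to
\[
\begin{cases}
v(ab',a'b)&\text{if }|a|+|b|=m,\\
v\big((a/\bx)b',(a'/\bx)b\big)+v\big(a(b'/\bx),a'(b/\bx)\big)&\text{if }|a|+|b|=m+1.
\end{cases}
\]

Call $a\subset\alpha$ \textbf{tight} if every other partition containing $a$, with the size and content of $\alpha$, has larger $\Psi$. None of those partitions is then a loop. If $\alpha/a$ is a ribbon of length $2$ or $3$, then $a$ is tight, because the added contents are distinct. If $\alpha$ has distinct parts and $\alpha/a$ consists of the ends of two consecutive rows, then $a$ is tight too. Indeed, no box addable to $a$ has content strictly between those two. In that case $ap_2$ has no constituent of content $c(\alpha)$.

\begin{lemma}\label{shapes}
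Up to transposition, $\alpha=(2,2)$ or $\alpha=(r,s)$ with $r>s\ge0$.
\end{lemma}

\begin{proof}
The facts above are symmetric under transposition. We distinguish cases by the removable dominoes.

\emph{Both kinds, and at least two corners.} Let $\alpha/a$ be a horizontal domino, $\alpha/a'$ a vertical domino, and $\alpha/a''$ two corners. By tightness, $[a,e_2]$ and $[a',h_2]$ have norm one. Their inner product is at least $v(\alpha,\alpha)$, so they are equal. Their inner products with $[a'',p_2]$ are $v(\alpha,a''e_2)>0$ and $-v(\alpha,a''h_2)<0$, a contradiction.

\emph{Both kinds, and one corner.} Here $\alpha$ is a rectangle. Unless it is $(2,2)$, we may assume that it has at least three columns. In any other partition of size $m$, the added contents lie outside an interval containing the removed ones. If the total content is unchanged, $\Psi$ therefore increases. So $\alpha$ is the only nearby loop of size $m$.

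With $a,a'$ as above, form $a_1$ and $a_2$ by adding a box to $a$ in the first row and in a new row, respectively. Form $a_3$ by adding a box to $a'$ in a new row. Then $[a_1,e_2]$ and $[a_2,e_2]$ are orthonormal. Each has inner product at least one with the norm one vector $[a_3,h_2]$. This is impossible.

\emph{Only horizontal dominoes.} Here $\alpha$ has distinct parts. Suppose it has at least three rows. Let $x=[a,e_2]$, with $\alpha/a$ a horizontal domino. Let $g_{ij}=[a_{ij},p_2]$, where $\alpha/a_{ij}$ consists of the ends of rows $i$ and $j$. Then $\|x\|=1$ and $\ip x{g_{ij}}\ge1$. The vectors $g_{12},g_{23}$ have squared norm $2$, and they are orthogonal to each other and to $g_{13}$. Hence $\|2x-g_{12}-g_{23}\|^2\le0$, so $\ip x{g_{13}}=0$, a contradiction.

\emph{No domino.} Here $\alpha$ is a staircase. Suppose it has at least three rows. There are two partitions $a$ with $\alpha/a$ a ribbon of length $3$, and its skew Schur function is $(2,1)$. The four vectors $[a,h_3]$, $[a,e_3]$ are orthonormal. Let $\alpha/a'$ consist of the ends of the first three rows. Then $a'p_3$ has no constituent of content $c(\alpha)$, so $\|[a',p_3]\|^2=3$. Its inner products with the four vectors are $-v(\alpha,a'h_3)$ and $-v(\alpha,a'e_3)$, which are at most $-1$. This violates Bessel's inequality.
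\end{proof}

\begin{theorem}\label{none}
There is no isolated loop.
\end{theorem}

\begin{proof}
By Lemma \ref{shapes}, $D=D(\alpha,\emptyset)$ has at most four elements, so Corollary \ref{mirror} applies. For $(r,s)$ with $r>s\ge2$, the set $D=\{N-3,N-1,N+2s-3,N+2r-1\}$ has no centre of symmetry, and likewise for the transpose. The shape $(2,2)$ gives $k=N$. Since $k-N\ge0$ and $k-N\ne0,2$, what remains is
\[
\alpha=(t+1,1)\ \text{ or }\ \alpha=(t),\qquad k-N=2t-2,\qquad t\ge3.
\]
In both cases no other partition has the size and content of $\alpha$. Put $V=v(\alpha,\alpha)\ge1$.

\emph{The shape $(t+1,1)$.} The vectors
\[
[(t-1,2),e_2],\qquad[(t-1,1,1),e_2],\qquad[(t,1),e_2]
\]
are orthogonal, with squared norms $1$, $1$ and $1+2V$. Each has inner product $V$ with $[(t+1),p_2]$, whose squared norm is $2$. Bessel's inequality gives $2V^2+V^2/(1+2V)\le2$, which is false.

\emph{The shape $(t)$.} By \eqref{twist}, a nearby vacuum pair of size $t+2$ has total content $t^2+t-2=2c((t+1,1))$. So either both members are $(t+1,1)$, or one is $(t+2)$ and the other has the content of $(t,1,1)$. The second kind does not occur in the inner products below. Put $V'=v((t+1,1),(t+1,1))\ge0$. By \eqref{koike}, the vectors
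\[
[(t-2),\emptyset],\quad[(t-1),\bx],\quad[(t-2,1),\bx],\quad[(t-1,1),e_2],\quad[(t),h_2]
\]
have Gram matrix
\[
\begin{pmatrix}
1&0&0&0&V\\
0&1+V&0&0&2V\\
0&0&1&0&V\\
0&0&0&1+V&V+V'\\
V&2V&V&V+V'&1+3V+V'
\end{pmatrix}.
\]
Positivity requires
\[
2V^2+\frac{4V^2}{1+V}+\frac{(V+V')^2}{1+V}\le1+3V+V'.
\]
The first two terms sum to at least $4V\ge1+3V$, and the third exceeds $V'$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Theorem \ref{none} contradicts Propositions \ref{generic} and \ref{resonant}. So the sequence assumed in \S\ref{pre} does not exist, and Theorem \ref{gannon} applies for all large $n$.
\end{proof}

\section{Summary}\label{sum}

\textbf{Main results:} Let $N+k\ge n_0$ and $k\notin\{N-2,N,N+2\}$. In every modular invariant of $SU(N)$ at level $k$, the vacuum couples only to simple currents. The modular invariants are exactly the matrices $I_d$ and $CI_d$, with $d\mid N$ and $k'd$ even.

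Each of these matrices is the modular invariant of a module category \cite{EG}. For a module category with invariant $M$, the character $\lambda\mapsto S_{\lambda\mu}/S_{0\mu}$ of the Verlinde algebra occurs in its Grothendieck group with multiplicity $M_{\mu\mu}$ \cite{BEK,KH}. This gives the converse direction of the correspondence asked for by Kac and Gannon.

\begin{corollary}
In this range, every modular invariant $M$ comes from a module category over quantum $\mathfrak{sl}_N$ at level $k$. The diagonal entries of $M$ are the multiplicities $m_\Pi$ of \cite{LW} for the representation $\Pi$ given by its higher Dynkin diagram.
\end{corollary}

\end{document}
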